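\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Automatic sequences in progressions]{The level of distribution\\ of automatic sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study automatic sequences in arithmetic progressions to large moduli, and prove that every automatic sequence has level of distribution $1$, with a power saving. This analogue of the Elliott--Halberstam conjecture was known for sum-of-digits functions. More precisely, up to $x$ the sequence is evenly distributed among all residue classes for all but $O(D^{1/2+\eps})$ of the admissible moduli $d\le D\le x^{1-\eps}$. The exponent $1/2$ is optimal, already for the Thue--Morse sequence. Among admissible moduli built from a fixed finite set of primes not dividing the base, there are no exceptions.
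\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction, notation and statement of results}

\subsection{Distribution in progressions to large moduli}
Given a bounded sequence $a:\N_0\to\C$, a basic problem of analytic number theory is to estimate
\[
E_a(x;d)=\max_{y\le x}\ \max_{r \bmod d}\ \Bigl|\sum_{\substack{0\le n<y\\ n\equiv r \bmod d}}a(n)-\frac1d\sum_{0\le n<y}a(n)\Bigr|
\]
for moduli $d$ as large as possible. The trivial bound for $d\le x$ is $O(x/d)$. One says that $a$ has \emph{level of distribution} $\theta$ if, for all $\eps,A>0$,
\begin{equation}\label{eq:level}
\sum_{d\le x^{\theta-\eps}}E_a(x;d)=O\left(x(\log x)^{-A}\right).
\end{equation}
Here $d$ may be required to be coprime to a fixed integer, as the example $a(n)=(-1)^n$ makes necessary. The natural limit is $\theta=1$. For the primes, the corresponding statement is the Bombieri--Vinogradov theorem when $\theta=1/2$, and the Elliott--Halberstam conjecture \cite{EH} when $\theta=1$.

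Estimates of this kind have two standard uses.
\begin{itemize}
\item They are the input of sieve methods, whose strength grows with $\theta$.
\item Since they are uniform in the residue class, they and their variants control sparse subsequences which are locally close to progressions.
\end{itemize}

Let $s_q(n)$ be the sum of the digits of $n$ in base $q$, and let $t(n)=(-1)^{s_2(n)}$ be the Thue--Morse sequence. For sequences defined by digits, the subject has developed in three directions.

\begin{enumerate}
\item Raising the level for $t$. Fouvry and Mauduit \cite{FM1} obtained $\theta=0.5924$, M\"ullner and Spiegelhofer \cite{MS} obtained $\theta=2/3$, and Spiegelhofer \cite{Sp} reached $\theta=1$.
\item Treating other sequences. For $s_q(n)$ in residue classes, a level tending to $1$ as $q\to\infty$ was found in \cite{FM2}, and level $1$ for each $q$ is due to Toumi \cite{To}. The Zeckendorf sum of digits is treated in \cite{DMS}.
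\item Treating individual moduli. Gelfond \cite{Ge} proved that $E_t(x;d)=O(x^{\log 3/\log 4})$ for every $d$, which is non-trivial for $d\le x^{0.207}$. The binary sum of digits along the multiples of a large power of $3$ was studied by Drmota and Spiegelhofer \cite{DS}.
\end{enumerate}

The natural class containing the Thue--Morse sequence is that of automatic sequences. The proofs of level $1$ just quoted use the additivity of the sum of digits, which a general automatic sequence does not have, and we know of no proof even for the Rudin--Shapiro sequence. In this paper we establish level $1$ for the whole class. We also determine how many moduli can behave badly, a question which to our knowledge was open for $t$ as well.

\subsection{Automatic sequences}
Fix a base $q\ge2$. For a word $z$ in the digits $0,\dots,q-1$, let $[z]$ be the integer it represents and $\abs{z}$ its length.

\subsubsection{The transition monoid}
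A sequence $a$ is \emph{$q$-automatic} if a finite automaton computes $a(n)$ from the digits of $n$; see \cite{AS}. The automaton can be chosen to ignore leading zeros. Passing to its transition monoid, we obtain a finite monoid $\cS$, a morphism $\mu$ from words onto $\cS$, and a map $\tau:\cS\to\C$ such that
\begin{equation}\label{eq:monoid}
a([z])=\tau(\mu(z))\quad\text{for every word } z .
\end{equation}
Each element of $\cS$ is the image of a word of length less than $\#\cS$. For $y\in\Z$, we write $\mu_w(y)$ for the image of the $w$-digit word representing $y\bmod q^w$.

\subsubsection{The uniform and the structured part}
The Gowers norms on a finite abelian group $G$ are given by
\[
\norm{f}_{U^\rho(G)}^{2^\rho}=\E_{x,h_1,\dots,h_\rho\in G}\prod_{\omega\in\{0,1\}^\rho}\mathcal C^{\abs\omega}f(x+\omega\cdot h),
\]
where $\mathcal C$ is complex conjugation. For $[N]=\{0,\dots,N-1\}$ one sets
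\[
\norm f_{U^\rho[N]}=\norm{f1_{[N]}}_{U^\rho(G)}\big/\norm{1_{[N]}}_{U^\rho(G)},
\]
with $G=\Z/N'\Z$ and any $N'>2\rho N$. A bounded sequence $u$ is \emph{highly Gowers uniform} if for each $\rho\ge1$ there is $c_\rho>0$ with $\norm u_{U^\rho[N]}=O(N^{-c_\rho})$. Konieczny \cite{Ko} proved this for the Thue--Morse and Rudin--Shapiro sequences. We shall use the following general theorem.

\begin{thm}[Byszewski, Konieczny and M\"ullner {\cite[Theorems A and C]{BKM}}]\label{thm:BKM}
Let $a$ be $q$-automatic. After replacing $q$ by one of its powers, we have $a=a_{\rm str}+a_{\rm uni}$, where $a_{\rm uni}$ is highly Gowers uniform and
\[
a_{\rm str}(n)=F\bigl(n\bmod M,\ a_{\rm fs}(n),\ a_{\rm bs}(n)\bigr).
\]
Here $M$ is coprime to $q$, and $a_{\rm fs}$, $a_{\rm bs}$ are forward and backward synchronizing $q$-automatic sequences. If $a$ is orthogonal to every periodic sequence, then $a$ itself is highly Gowers uniform.
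\end{thm}

Synchronization will enter only through the following property. There is a non-empty word $z_0$ such that $a_{\rm fs}(n)$ is determined by any suffix of the expansion of $n$ containing $z_0$, and $a_{\rm bs}(n)$ is determined by the length of the expansion and any prefix containing $z_0$. Note that $a_{\rm uni}=a-a_{\rm str}$ is automatic.

\subsection{Statement of the main result}\

\noindent{\bf Notation}: We write $e(x)=e^{2\pi ix}$, and $\norm x$ for the distance from $x\in\R$ to $\Z$. The symbol $\E$ denotes an average. Both $f\lesssim g$ and $f=O(g)$ mean $\abs f\le Cg$. The constant may depend on the sequence, on $q$, $\eps$ and $\cP$, and on the fixed parameters $\rho,R,\kappa,J$ introduced below.

\begin{thm}\label{thm:main}
Let $a$ be a $q$-automatic sequence. There is an integer $m\ge1$ such that for every $0<\eps\le1/4$ there is $\delta>0$ for which the following hold for all $x\ge2$.
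\begin{enumerate}
\item The sequence has level of distribution $1$:
\[
\sum_{\substack{d\le x^{1-\eps}\\ (d,m)=1}}E_a(x;d)\lesssim x^{1-\delta}.
\]
\item For $1\le D\le x^{1-\eps}$, the estimate
\begin{equation}\label{eq:good}
E_a(x;d)\lesssim \frac{x^{1-\delta}}{d}
\end{equation}
holds for all but $O(D^{1/2+\eps})$ of the moduli $d\le D$ coprime to $m$. For the Thue--Morse sequence, $1/2$ cannot be replaced by a smaller constant.
\item Let $\cP$ be a finite set of primes not dividing $qm$. Then \eqref{eq:good} holds for every $d\le x^{1-\eps}$ whose prime factors lie in $\cP$.
\end{enumerate}
If $a$ is orthogonal to every periodic sequence, one can take $m=1$.
\end{thm}

For highly Gowers uniform sequences we prove more, namely cancellation on short progressions starting at an arbitrary point; see Theorem \ref{thm:short}.

\subsubsection{On the method of proof}
The idea of removing blocks of digits by shifting along the progression, until only a Gowers norm is left, is due to Spiegelhofer \cite{Sp}, who built on the work of Mauduit and Rivat \cite{MR}. Combining it with Theorem \ref{thm:BKM} was suggested in \cite{BKM}, with a view to Piatetski-Shapiro subsequences.

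We carry out the removal in a form that needs no additivity. By \eqref{eq:monoid}, an automatic sequence is a bounded sum of products of functions of separate digit blocks. If the sequence is uniform, then the factor attached to \emph{any} prescribed window of digits is uniform. In \S2 we prove this, and we use Poisson summation to find multiples of $d$ which advance the window by one unit while almost fixing another block. They exist unless $d$ satisfies an explicit Diophantine relation, in which case we call $d$ \emph{tied} at the window.

In \S3 we show that a single window at which $d$ is not tied gives cancellation. A bad modulus is therefore tied everywhere, and in \S4 we find that this determines half of its digits from the other half. For moduli composed of fixed primes we exclude the relation by the Subspace Theorem. That argument is in the manner of Corvaja and Zannier \cite{CZ}, and the Subspace Theorem serves a related purpose in \cite{DS}. The structured part and the lower bound are treated in \S5, and \S6 compares the results with earlier ones.

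\section{Harmonic analysis of digit blocks}

In \S\S2--4, $u$ denotes a $q$-automatic, highly Gowers uniform sequence with $\abs u\le1$, represented by $(\cS,\mu,\tau)$ as in \eqref{eq:monoid}. We put $W=q^w$, where $w$ is a large integer.

\subsection{Uniformity in a window}
We need two standard facts. First, if $\rho\ge2$, $\abs f\le 1$ and $P\subset[N]$ is an arithmetic progression, then
\begin{equation}\label{eq:restrict}
\norm{f1_P}_{U^\rho[N]}\lesssim\norm f_{U^\rho[N]}^{\alpha_\rho}
\end{equation}
for some $\alpha_\rho>0$; see \cite[\S2]{BKM}. Second, suppose that $\abs{g_i}\le1$ and that $g_i(k_1,\dots,k_\rho)$ does not depend on $k_i$. Then $\rho$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
\Bigl|\E_{k\in G^\rho}\,f(k_1+\dots+k_\rho)\prod_{i=1}^\rho g_i(k)\Bigr|\le\norm f_{U^\rho(G)} .
\end{equation}

\begin{lem}\label{lem:window}
For each $\rho\ge2$ there is $\delta_0\in(0,1)$ with the following property. Let $\sigma,\sigma'\in\cS$ and $v(y)=\tau(\sigma\mu_{2w}(y)\sigma')$. Let $g_1,\dots,g_\rho$ be functions on $[W]^\rho$ with $\abs{g_i}\le1$ and $g_i$ independent of $k_i$. Then, uniformly in $y_0\in\Z$,
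\[
\E_{k\in[W]^\rho}\,v(y_0+k_1+\dots+k_\rho)\prod_{i=1}^\rho g_i(k)\lesssim W^{-\delta_0}.
\]
\end{lem}

\begin{proof}
Put $y=y_0+k_1+\dots+k_\rho$. The integer $p=\floor{y/W}$ takes at most $\rho+1$ values, so it is enough to bound the contribution of one of them. Choose words $z,z'$ of length less than $\#\cS$ with $\mu(z)=\sigma\mu_w(p)$ and $\mu(z')=\sigma'$, and let $\lambda=\abs{z'}$. For $pW\le y<(p+1)W$, \eqref{eq:monoid} gives
\[
v(y)=\tau\bigl(\mu(z)\mu_w(y)\mu(z')\bigr)=u\bigl(A+q^\lambda(y-pW)\bigr),\qquad A=[z]q^\lambda W+[z'].
\]
These arguments of $u$ form a progression $P\subset[N]$, where $N=q^{2\#\cS}W$. Extend $f=u1_P$ by zero to $\Z$. The contribution in question is then
\[
T=\E_{k\in[W]^\rho}\,f\bigl(B+q^\lambda(k_1+\dots+k_\rho)\bigr)\prod_i g_i(k),
\]
with an integer $B=O(W)$.

Choose a prime $N'\lesssim W$ which exceeds $q$, $2\rho N$, and twice the absolute value of every argument of $f$ occurring in $T$. Let $G=\Z/N'\Z$, and regard $f$ as a function on $G$ supported in $P$. We can write $T$ as $(N'/W)^\rho$ times an average over $G^\rho$, absorbing each condition $k_i\in[W]$ into some $g_{i'}$ with $i'\ne i$. The norm of $U^\rho(G)$ is invariant under invertible affine changes of variable. Hence \eqref{eq:box} and \eqref{eq:restrict} yield
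\[
T\lesssim\norm f_{U^\rho(G)}\le\norm{u1_P}_{U^\rho[N]}\lesssim W^{-c_\rho\alpha_\rho}.\qedhere
\]
\end{proof}

\subsection{Carries along a progression}
The next estimate requires no equidistribution hypothesis.

\begin{lem}\label{lem:carry}
Let $\theta,\varphi\in\R$ and $h\in\Z$, and suppose that $h\theta=b+\eta$ with $b\in\Z$ and $\abs\eta<1$. Among any $N$ consecutive integers $n$, all but at most $\abs\eta N+2\abs h$ satisfy
\[
\floor{\theta(n+h)+\varphi}=\floor{\theta n+\varphi}+b .
\]
\end{lem}

\begin{proof}
If $\eta=0$ there are no exceptions, so assume $\eta\neq0$, and hence $h\ne0$. The identity fails exactly when $\theta n+\varphi$ lies modulo $1$ in a certain half-open arc of length $\abs\eta$. Along a residue class modulo $\abs h$, the point $\theta n+\varphi$ moves around the circle in equal steps of length $\abs\eta$, so it enters the arc at most once per revolution. A class with $T$ members thus contains at most $\abs\eta T+2$ exceptions. Now sum over the classes.
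\end{proof}

\subsection{Poisson summation and the choice of shifts}
Fix integers $R\ge4$ and $\kappa\ge1$. For $0\le j\le R-2$ let
\[
I_j=\{0,\dots,R-1\}\setminus\{j,j+1\}.
\]
The \emph{window at $j$} consists of the digits number $j$ and $j+1$ in base $W$, and $I_j$ indexes the remaining blocks.

\begin{defn}\label{def:tied}
A \emph{critical frequency at $j$} is a number
\begin{equation}\label{eq:xi}
\xi=\frac{l}{W^{j+2}}+\frac{l'}{W^{i+1}},\qquad i\in I_j,\quad l,l'\in\Z,\quad \abs l,\abs{l'}\le W^5,
\end{equation}
such that $\norm{W^j\xi}>1/4$. A positive integer $d$ is \emph{tied at $j$} if $\norm{d\xi}\le W^{-\kappa}$ for some critical frequency $\xi$ at $j$. Otherwise $d$ is \emph{free at $j$}.
\end{defn}

\begin{lem}\label{lem:shift}
Let $W$ be large and let $d$ be free at $j$. For each $i\in I_j$ there is an integer $h_i$ with $\abs{h_i}\le W^{\kappa+6}$ such that
\begin{equation}\label{eq:shift}
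\norm{\frac{h_id-W^j}{W^{j+2}}}\le W^{-4},\qquad \norm{\frac{h_id-W^j}{W^{i+1}}}\le W^{-4}.
\end{equation}
\end{lem}

\begin{proof}
Fix a smooth even function $\chi\ge0$, supported in $[-1,1]$, with $\widehat\chi\ge0$ and $\widehat\chi(0)=1$. The convolution square of an even bump function will do. By Poisson summation,
\[
\Psi(x):=W^4\sum_{n\in\Z}\chi\bigl(W^4(x+n)\bigr)=\sum_{l\in\Z}\widehat\chi(l/W^4)\,e(lx),
\]
and $\Psi(x)=0$ when $\norm x>W^{-4}$. Let $H=W^{\kappa+6}$, and take the Fej\'er weights $\omega(h)=H^{-1}\max(0,1-\abs h/H)$. The function $\Phi(\theta)=\sum_h\omega(h)e(h\theta)$ satisfies
\[
\Phi(0)=1,\qquad 0\le\Phi(\theta)\le\min\bigl(1,(2H\norm\theta)^{-2}\bigr).
\]
It suffices to show that
\[
\Sigma=\sum_h\omega(h)\,\Psi\Bigl(\frac{hd-W^j}{W^{j+2}}\Bigr)\Psi\Bigl(\frac{hd-W^j}{W^{i+1}}\Bigr)
\]
is positive. Expanding both factors and taking real parts, we obtain
\[
\Sigma=\sum_{l,l'\in\Z}\widehat\chi(l/W^4)\,\widehat\chi(l'/W^4)\,\Phi(d\xi)\cos(2\pi W^j\xi),
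\]
where $\xi=lW^{-j-2}+l'W^{-i-1}$. We divide the terms into three groups.

The terms with $\max(\abs l,\abs{l'})>W^5$ contribute $O(W^{-2})$, by the rapid decay of $\widehat\chi$. Among the others, those with $\norm{W^j\xi}\le1/4$ are non-negative, and $l=l'=0$ contributes $1$. In the remaining $O(W^{10})$ terms the frequency $\xi$ is critical. Since $d$ is free, each of them has $\norm{d\xi}>W^{-\kappa}$, and so $\Phi(d\xi)\le W^{-12}$. Therefore $\Sigma\ge1-O(W^{-2})>0$.
\end{proof}

\section{Cancellation along a progression}

This section is devoted to the following criterion, which concerns one modulus at a time.

\begin{thm}\label{thm:free}
Fix $R\ge4$ and $\kappa\ge1$, and put $L=W^{\kappa+8}$. There is $\delta_0>0$ such that, if $dL\le W^R$ and $d$ is free at some $j\in\{0,\dots,R-2\}$, then
\[
\sum_{0\le n<N}u(r+nd)\lesssim (N+L)\,W^{-\delta_0}
\]
for all integers $r,N\ge0$.
\end{thm}

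\subsection{Separation of the blocks}
We may assume that $W$ is large. Cutting the sum into pieces, we see that it is enough to prove the bound $O(LW^{-\delta_0})$ when $N\le L$. Since $dL\le W^R$, the integer $\floor{(r+nd)/W^R}$ then takes at most two values. After one more cut we may assume that it is constant.

For $x\in\Z$ let
\[
b_i(x)=\floor{x/W^i}\bmod W\quad(i\in I_j),\qquad b_*(x)=\floor{x/W^j}\bmod W^2 .
\]
We use \eqref{eq:monoid} and distinguish the possible values of $\mu_w(b_i(x))\in\cS$ for $i\in I_j$. This expresses $u(r+nd)$, for $0\le n<N$, as a sum of $(\#\cS)^{R-2}$ functions of the form
\[
G(n)=v\bigl(b_*(r+nd)\bigr)\prod_{i\in I_j}f_i\bigl(b_i(r+nd)\bigr).
\]
Here each $f_i$ takes values in $\{0,1\}$, and $v$ is a function as in Lemma \ref{lem:window}. This formula defines $G(n)$ for all $n\in\Z$, and $\abs G\le1$.

\subsection{Estimates}
Let $h_i$, $i\in I_j$, be given by Lemma \ref{lem:shift}. For $k\in[W]^{I_j}$ put $h(k)=\sum_ik_ih_i$. Then $h(k)=O(W^{\kappa+7})=O(L/W)$, and so
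\begin{equation}\label{eq:avg}
\sum_{0\le n<N}G(n)=\E_k\sum_{0\le n<N}G\bigl(n+h(k)\bigr)+O(L/W).
\end{equation}
We fix $k$ and examine the factors of $G(n+h(k))$.

\emph{The blocks $i\in I_j$.} The number $W^j/W^{i+1}$ is an integer if $i<j$, and is at most $W^{-3}$ if $i\ge j+2$. By \eqref{eq:shift}, we have $\norm{h_id/W^{i+1}}\le2W^{-3}$ in both cases. Hence $k_ih_id/W^i$ lies within $2/W$ of a multiple of $W$. Lemma \ref{lem:carry}, with $\theta=d/W^i$ and $h=k_ih_i$, shows that
\[
b_i\bigl(r+(n+h(k))d\bigr)=b_i\bigl(r+(n+h(k)-k_ih_i)d\bigr)
\]
for all but $O(L/W)$ values of $n$. The right-hand side does not depend on $k_i$.

\emph{The window.} By \eqref{eq:shift}, each $h_id/W^j$ lies within $W^{-2}$ of an integer congruent to $1$ modulo $W^2$. Hence $h(k)d/W^j$ lies within $R/W$ of an integer congruent to $\sum_ik_i$ modulo $W^2$. Lemma \ref{lem:carry}, with $\theta=d/W^j$ and $h=h(k)$, shows that
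\[
b_*\bigl(r+(n+h(k))d\bigr)\equiv b_*(r+nd)+\sum_ik_i\pmod{W^2}
\]
for all but $O(L/W)$ values of $n$.

Inserting these identities in \eqref{eq:avg}, and recalling that $v$ has period $W^2$, we get
\[
\sum_{0\le n<N}G(n)=\sum_{0\le n<N}\E_k\,v\Bigl(b_*(r+nd)+\sum_ik_i\Bigr)\prod_{i\in I_j}g_{i,n}(k)+O(L/W),
\]
where $\abs{g_{i,n}}\le1$ and $g_{i,n}$ is independent of $k_i$. By Lemma \ref{lem:window} with $\rho=R-2$, each average over $k$ is $O(W^{-\delta_0})$. This proves Theorem \ref{thm:free}.

\section{Counting the tied moduli}

We now show that the criterion applies to almost all moduli, and deduce the following.

\begin{thm}\label{thm:short}
Let $u$ be $q$-automatic and highly Gowers uniform, and let $0<\eps\le1$. There is $\delta_1>0$ such that the estimate
\begin{equation}\label{eq:short}
\sum_{0\le n<N}u(r+nd)\lesssim (N+D^\eps)\,D^{-\delta_1}\qquad\text{for all integers } r,N\ge0
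\end{equation}
holds in each of the following cases:
\begin{enumerate}
\item for all but $O(D^{1/2+\eps})$ of the moduli $d\le D$, for every $D\ge1$;
\item with $D=d$, for every $d$ whose prime factors lie in a given finite set $\cP$ of primes not dividing $q$.
\end{enumerate}
\end{thm}

\subsection{Parameters and critical frequencies}
Put $C_0=5+5\log_2q$, and fix integers
\[
\kappa\ge\max\bigl(25,(C_0+12)/\eps\bigr),\qquad J\ge2/\eps,\qquad R=\kappa J+\kappa+8 .
\]
Given $D$, let $w\ge1$ be the least integer with $W^{\kappa J}>D$. Then
\[
D<W^{\kappa J}\lesssim D,\qquad L=W^{\kappa+8}\le W^{2\kappa}\lesssim D^\eps,\qquad DL\le W^R.
\]
By Theorem \ref{thm:free}, the estimate \eqref{eq:short} holds with $\delta_1=\delta_0/(\kappa J)$ for every $d\le D$ which is free at one of the positions $j=\kappa,2\kappa,\dots,J\kappa$.

We call the frequency \eqref{eq:xi} \emph{upper} if $i>j$, and \emph{lower} if $i<j$.

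\begin{lem}\label{lem:freq}
Let $\xi$ be a critical frequency at $j$.
\begin{enumerate}
\item If $\xi$ is upper, then $\frac14W^{-j}<\abs\xi\le2W^{3-j}$.
\item If $\xi$ is lower, then $\xi=\Lambda/W^{j+2}$ with an integer $\Lambda$ such that $\gcd(\Lambda,W^n)\le2W^{C_0}$ for all $n\geq 1$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part is immediate from the definition. In the second, $\Lambda=l+l'W^g$ with $g=j+1-i\ge2$. As $W^j\xi=\Lambda/W^2$ is not an integer, both $\Lambda$ and $l$ are non-zero.

If $g\le5\log_2q$, then $0<\abs\Lambda\le2W^{C_0}$ and we are done. Otherwise $2^{wg}>W^5\ge\abs l$. Every prime dividing $q$ then divides $W^g$ to a higher power than it divides $l$, so it divides $\Lambda$ and $l$ to the same power. It follows that $\gcd(\Lambda,W^n)\le\abs l\le W^5$.
\end{proof}

\subsection{General moduli}
To prove part (1) of Theorem \ref{thm:short}, we count the integers $d<W^{\kappa J}$ which are tied at $j=\kappa\nu$ for every $\nu=1,\dots,J$. There are $O(W^{10J})$ ways to choose a critical frequency $\xi_\nu$ at each of these positions. We fix a choice and count the $d$ satisfying
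\[
\norm{d\xi_\nu}\le W^{-\kappa}\qquad(1\le\nu\le J).
\]
Expand $d$ in base $W^\kappa$:
\[
d=\sum_{\nu=1}^Jd_\nu W^{\kappa(\nu-1)},\qquad 0\le d_\nu<W^\kappa .
\]
Fix $\nu$ and put $j=\kappa\nu$.

\emph{If $\xi_\nu$ is upper, then $d_{\nu+1},\dots,d_J$ leave $O(W^3)$ possibilities for $d_\nu$.} These digits confine $d$ to an interval of length $W^j$. By Lemma \ref{lem:freq}, the integer $b$ nearest to $d\xi_\nu$ can take only $O(W^3)$ values. For each of them,
\[
\abs{d-b/\xi_\nu}\le W^{-\kappa}/\abs{\xi_\nu}<4W^{j-\kappa},
\]
which leaves $O(1)$ values of $\floor{d/W^{j-\kappa}}$.

\emph{If $\xi_\nu$ is lower, then $d_1,\dots,d_{\nu-1}$ leave $O(W^{C_0+2})$ possibilities for $d_\nu$.} Write $d=d'+W^{j-\kappa}y$, where $d'$ is given by these digits and $y\equiv d_\nu\pmod{W^\kappa}$. The condition reads
\[
\norm{d'\xi_\nu+\frac{\Lambda y}{W^{\kappa+2}}}\le W^{-\kappa}.
\]
It restricts $\Lambda y$ to at most $2W^2+1$ classes modulo $W^{\kappa+2}$. By Lemma \ref{lem:freq}, each class arises from at most $2W^{C_0}$ values of $y$ modulo $W^{\kappa+2}$.

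At least $J/2$ of the $\xi_\nu$ are of the same kind. If this kind is upper, we choose the digits of $d$ from the top down, and otherwise from the bottom up. In either case at least $J/2$ digits have $O(W^{C_0+2})$ possibilities each, and the others have at most $W^\kappa$. The total number of $d$ is therefore
\[
\lesssim W^{10J}\cdot W^{(C_0+2)J}\cdot W^{\kappa J/2}\lesssim D^{1/2+(C_0+12)/\kappa}\le D^{1/2+\eps}.
\]
This proves part (1).

\subsection{Moduli with fixed prime factors}
We use the Subspace Theorem of Schmidt and Schlickewei in the following form \cite{Sc}, \cite[Chapter 7]{BG}. Let $S$ be a finite set of places of $\Q$ containing $\infty$, and let $\gamma>0$. For each $v\in S$, let $\ell_{v,0},\dots,\ell_{v,s}$ be linearly independent rational linear forms in $s+1$ variables. Then the non-zero $X\in\Z^{s+1}$ with
\begin{equation}\label{eq:subspace}
\prod_{v\in S}\prod_{k=0}^s\abs{\ell_{v,k}(X)}_v\le\bigl(\max_k\abs{X_k}\bigr)^{-\gamma}
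\end{equation}
lie in finitely many proper subspaces of $\Q^{s+1}$.

For part (2) of Theorem \ref{thm:short} we take $D=d$. It suffices to show that all but finitely many of the $d$ in question are free at $j=\kappa$. Suppose on the contrary that infinitely many of them satisfy $\norm{d\xi}\le W^{-\kappa}$, with $\xi$ critical at $\kappa$. Here $W$ and $\xi$ depend on $d$, and $W\to\infty$.

If the two exponents of $W$ in \eqref{eq:xi} differ by at most $6$, we combine the two terms into one. We also discard a vanishing term. This gives
\[
\xi=\sum_{k=1}^sl_kW^{-e_k},\qquad s\in\{1,2\},\quad 0<\abs{l_k}\le W^{12},\quad 1\le e_k\le R .
\]
When $s=2$, one of the two terms is at least $W^2$ times the other in absolute value. We pass to a subsequence on which $s$ is constant.

Let $b$ be the integer nearest to $d\xi$, let $e_0=\max_{1\le k\le s}e_k$, and set
\[
X_0=bW^{e_0},\qquad X_k=d\,l_kW^{e_0-e_k}\quad(1\le k\le s).
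\]
Let $S$ consist of $\infty$, the primes in $\cP$, and the primes dividing $q$. At $\infty$ take the forms $X_0-\sum_{k\ge1}X_k,\,X_1,\dots,X_s$, and at the finite places take $X_0,\dots,X_s$. We have
\[
\Bigl|X_0-\sum_{k\ge1}X_k\Bigr|\le W^{e_0-\kappa},\qquad \prod_{p\in S\setminus\{\infty\}}\abs{X_0}_p\le W^{-e_0}.
\]
For $k\geq1$, the product formula gives $\prod_{v\in S}\abs{X_k}_v\le\abs{l_k}\le W^{12}$. The left-hand side of \eqref{eq:subspace} is thus at most $W^{24-\kappa}\le W^{-1}$, while $\max_k\abs{X_k}\le W^{2R+13}$ for large $W$. So \eqref{eq:subspace} holds with $\gamma=1/(2R+13)$. Along a further subsequence we obtain a relation
\[
a_0X_0+\dots+a_sX_s=0
\]
with fixed integers $a_k$, not all zero.

The numbers $X_1,\dots,X_s$ are non-zero, and when $s=2$ the ratio of the larger to the smaller in absolute value tends to infinity. Hence $a_0\ne0$. Since $d$ divides $X_1,\dots,X_s$ and is coprime to $W$, it divides $a_0b$. Consequently
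\begin{equation}\label{eq:tooclose}
\norm{a_0\xi}\le\abs{a_0}\abs{\xi-b/d}\le\abs{a_0}/d\lesssim W^{-2\kappa},
\end{equation}
where we used $J\ge2$.

We now apply Lemma \ref{lem:freq}, with $W$ large. If $\xi$ is upper, then $\frac14W^{-\kappa}<\abs{a_0\xi}<\frac12$. If $\xi$ is lower, its reduced denominator divides $W^{\kappa+2}$ and is at least $\frac12W^{\kappa+2-C_0}>\abs{a_0}$. In both cases $\norm{a_0\xi}\ge W^{-\kappa-2}$, contradicting \eqref{eq:tooclose}. The proof of Theorem \ref{thm:short} is complete.

\section{Proof of the main theorem}

Decompose $a=a_{\rm str}+u$ by Theorem \ref{thm:BKM}, where $u=a_{\rm uni}$, and put $m=qM$. If $a$ is orthogonal to the periodic sequences, we take $u=a$ and $m=1$, and there is no structured part. Since $E_a\le E_{a_{\rm str}}+E_u$, we treat the two parts separately.

\subsection{The structured part}\label{sec:str}
We claim that $a_{\rm str}$ satisfies \eqref{eq:good} for \emph{every} $d\le x^{1-\eps}$ coprime to $qM$.

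Let $\gamma=\eps/4$, and let $q^\ell$ and $q^\lambda$ be the least powers of $q$ exceeding $x^\gamma$ and $x^{1-\gamma}$ respectively. Partition the integers $0\le n<y$ into cells according to the values of $\floor{n/q^\lambda}$ and $n\bmod Mq^\ell$. There are $O(x^{2\gamma})$ cells. Each is a progression with difference coprime to $d$, so a cell $K$ contains $\#K/d+O(1)$ integers congruent to $r$ modulo $d$.

Call a cell regular if $z_0$ occurs both in the expansion of $\floor{n/q^\lambda}$ and among the last $\ell$ digits of $n$. On a regular cell $a_{\rm str}$ is constant, so such a cell contributes $O(1)$ to the difference defining $E_{a_{\rm str}}(x;d)$.

For some $\eta\in(0,1)$, only $O(q^{(1-\eta)k})$ words of length at most $k$ avoid $z_0$. The other cells therefore contain $O(x^{1-\gamma\eta})$ integers in all. We conclude that
\[
E_{a_{\rm str}}(x;d)\lesssim\frac{x^{1-\gamma\eta}}d+x^{\eps/2},
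\]
and the claim follows because $x/d\ge x^\eps$.

\subsection{The uniform part}
The $U^2$ norm controls correlations with linear phases. Hence there is $c\in(0,1)$ such that
\[
\sum_{0\le n<y}u(n)e(n\theta)\lesssim x^{1-c}\qquad(y\le x,\ \theta\in\R).
\]
Detecting the residue class by additive characters, we find that $E_u(x;d)\lesssim x^{1-c}$ for all $d$. This proves \eqref{eq:good} for $u$ when $d\le x^{c/2}$. The case $\theta=0$ also shows that the subtracted term in $E_u(x;d)$ is always $O(x^{1-c}/d)$.

Now let $x^{c/2}<D\le x^{1-\eps}$ and $d\le D$. A residue class modulo $d$ has at most $2x/d$ members in $[0,x)$, and $D^\eps\le x^\eps\le x/d$. So whenever \eqref{eq:short} holds,
\[
E_u(x;d)\lesssim\frac xd\left(x^{-c\delta_1/2}+x^{-c}\right).
\]
Together with \S\ref{sec:str}, the two cases of Theorem \ref{thm:short} give the upper bound in part (2) and all of part (3) of Theorem \ref{thm:main}.

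For part (1), divide the moduli into $O(\log x)$ ranges $D/2<d\le D$. In each range, the moduli satisfying \eqref{eq:good} contribute $O(x^{1-\delta})$. Exceptions occur only if $D>x^{c/2}$. As $\eps\le1/4$, there are $O(D^{3/4})$ of them, and each contributes $O(x/D)$. Their total is $O(x^{1-c/8})$. Part (1) follows after decreasing $\delta$.

\subsection{Optimality of the exponent $1/2$}
Let $x=4^k$ and $d=f(2^k+1)$, with $f$ a positive integer and $d\le x$. A multiple of $d$ in $[0,x)$ has the form $g(2^k+1)$ with $0\le g<2^k$. Its binary expansion consists of two copies of that of $g$, so $t$ takes the value $1$ there. Since $\sum_{0\le n<x}t(n)=0$, we obtain
\[
E_t(x;d)\ge x/d .
\]
For $D=x^{1-\eps}$, the number of such $d\le D$ has order of magnitude
\[
x^{1/2-\eps}=D^{(1-2\eps)/(2-2\eps)},
\]
and the last exponent tends to $1/2$ as $\eps\to0$.

No coprimality condition removes these examples. Given $m$, take $k$ divisible by the order of $2$ modulo the odd part of $m$. Then $2^k+1$ is coprime to $m$, and a positive proportion of the $f$ are coprime to $m$ as well. This completes the proof of Theorem \ref{thm:main}.

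\section{Comparison with some results on the sum of digits}

For the Thue--Morse sequence, part (1) of Theorem \ref{thm:main} is the theorem of \cite{Sp}. That theorem is a mean value estimate. Through Markov's inequality it bounds the number of bad moduli $d\le D$, for $D$ a fixed power of $x$, by $D^{1-\eta}$ with a small $\eta>0$. Theorem \ref{thm:free} applies to each modulus separately, and this is what leads to the optimal exponent and to explicit families of good moduli. For example, Theorem \ref{thm:short} has the following immediate consequence.

\begin{cor}
Let $u:\N_0\to\{\pm1\}$ be the Thue--Morse or the Rudin--Shapiro sequence, and let $0<\eps\le1$. There is $\delta>0$ with the following property. For all but $O(D^{1/2+\eps})$ differences $d\le D$, and also for $d=D=3^k$ with any $k$, each sign has frequency $\frac12+O(D^{-\delta})$ in $u$ along every progression in $\N_0$ with difference $d$ and at least $D^\eps$ terms.
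\end{cor}

In two respects our method gives less than one would like. First, Toumi \cite{To} obtains an explicit saving for $s_q$, whereas our $\delta$ depends on the exponents $c_\rho$ of Theorem \ref{thm:BKM} with $\rho$ of order $\eps^{-2}$. The implied constant in part (3) is moreover ineffective. Second, the number of blocks has to stay bounded, so the progressions must be at least as long as a fixed power of the modulus. The question raised in \cite{Sp}, whether \eqref{eq:level} holds for $t$ with $d$ as large as $x(\log x)^{-B}$, is not answered here.

\end{document}
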